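\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tv}{\mathrm{TV}\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vp}{\varphi}

\begin{document}

\title[Late-time attractors with Gowdy symmetry]{Gravitational waves and late-time attractors for entropy solutions of the Einstein--Euler system with Gowdy symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Einstein--Euler system with pressure $p=K\rho$, $0<K<1$, and no cosmological constant, in Gowdy symmetry on the three-torus. For fluid data of arbitrarily large variation and initially weak gravitational waves of any polarization, we construct global entropy solutions and determine their late-time behavior. The total variation of the fluid decays like the inverse of conformal time. The spacetime converges to a flat Friedmann solution if $K<1/3$ and isotropizes if $K=1/3$. If $K>1/3$, the waves drive an open set of data, accumulating at the Friedmann data, to an anisotropic regime with explicit exponents.
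\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The flat Friedmann solutions with pressure $p=K\rho$ and no cosmological constant are the standard models of a decelerating universe. It is a basic question whether they attract their inhomogeneous perturbations, and one does not expect an answer among smooth solutions. Plane-symmetric solutions can break down in finite time \cite{RS}, and Gowdy-symmetric perturbations of Friedmann solutions are seen numerically to form shocks \cite{Ma}. Lifespans on fixed decelerating backgrounds are studied in \cite{OO}; polytropic fluids behave differently, see \cite{BFW}. Here we continue the solutions through their shocks and answer the question in the Gowdy class, which admits gravitational waves.

We consider on $[0,\infty)\times\T^3$, with $\T=\mathbb R/\Z$, the metrics
\begin{equation}\label{metric}
g=e^{2\Omega}(-dt^2+dx^2)+e^{2f}\big(e^{P}(dy+Q\,dz)^2+e^{-P}dz^2\big)
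\end{equation}
and a fluid with density $\rho>0$, velocity $U=e^{-\Omega}(\cosh\vp\,\partial_t+\sinh\vp\,\partial_x)$ and stress tensor $(1+K)\rho\,U\otimes U+K\rho\,g$. All unknowns depend only on $(t,x)$. The waves are described by the map $\Psi=(P,Q)$ into the hyperbolic plane, whose metric $dP^2+e^{2P}dQ^2$ and connection are denoted by $\la\cdot,\cdot\ra$ and $D$. With
\[
u=t-x,\quad v=t+x,\quad Y=f_uf_v,\quad Z=\pi e^{2\Omega}\rho,
\]
the Einstein equations consist of the evolution equations
\begin{equation}\label{evol}
\begin{gathered}
f_{uv}=(1-K)Z-2Y,\qquad \Omega_{uv}=Y-(1+K)Z-\tfrac14\la\Psi_u,\Psi_v\ra,\\
D_v\Psi_u=-f_v\Psi_u-f_u\Psi_v
\end{gathered}
\end{equation}
and the constraints
\begin{equation}\label{constr}
\begin{aligned}
f_{uu}+f_u^2-2\Omega_uf_u&=-(1+K)Ze^{2\vp}-\tfrac14|\Psi_u|^2,\\
f_{vv}+f_v^2-2\Omega_vf_v&=-(1+K)Ze^{-2\vp}-\tfrac14|\Psi_v|^2 .
\end{aligned}
\end{equation}
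The Euler equations are written out in Section~\ref{S2}.

Weak solutions in this symmetry class were first constructed, locally in time, by Barnes, LeFloch, Schmidt and Stewart \cite{BLSS}. Global areal foliations were obtained by LeFloch and Rendall \cite{LR} for finite energy and by Grubic and LeFloch \cite{GL} for bounded variation. See \cite{LL} for recent work with $T^2$ symmetry. To our knowledge, these results do not identify the late-time state. That state is known in vacuum, by work of Ringstr\"om \cite{Ri}. With a fluid it is known for the spatially homogeneous models of Bianchi type VII$_0$, where a bifurcation at $K=1/3$ was found in \cite{WHU,NHW}. We show that this bifurcation governs inhomogeneous solutions with shocks.

A \emph{data set of size $N$} prescribes $\Omega,f,\Psi$, their time derivatives, $\rho$ and $\vp$ at $t=0$. It satisfies \eqref{constr}, with $f_{tt}$ eliminated by \eqref{evol}, and the expansion condition $f_u,f_v>0$. Finally, $N$ bounds the sum of the norms of
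\[
\Omega,\,f,\,\Psi,\,\ln f_u,\,\ln f_v\in W^{1,\infty}(\T),\qquad \Omega_t,\,\Psi_t\in L^\infty(\T),\qquad \ln\rho,\,\vp\in BV(\T).
\]
We write $\oint$, or a bar, for the integral over $x\in\T$, and put $r=e^f$ and $A=r^2$. The wave energy and two conserved charges are
\[
E(t)=\oint A\big(|\Psi_u|^2+|\Psi_v|^2\big),\qquad
J=\Big(\oint Ae^{2P}Q_t,\ \oint A(P_t-e^{2P}QQ_t)\Big).
\]
We measure the state of the solution by
\[
\Theta=\frac ZY=\frac{4\pi\rho}{|g(\nabla f,\nabla f)|},\qquad
\vartheta=\vp-\frac12\ln\frac{f_u}{f_v},\qquad
\mathfrak a(t)=\frac{\oint\Omega_t}{\oint f_t}.
\]
These are the density in units of the expansion rate, the rapidity of the fluid relative to the normals of the level sets of $r$, and the ratio of the mean expansion rates across and along the orbits. On Friedmann solutions they equal $3/2$, $0$ and $1$.

\begin{definition}
A solution \emph{isotropizes} if, as $t\to\infty$, $\Theta\to3/2$ and $\vartheta\to0$ uniformly, and $\mathfrak a\to1$.
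\end{definition}

Our main result is the following. The notation $a\approx b$ means that $a/b$ stays between two positive constants.

\begin{theorem}\label{main}
Let $0<K<1$ and $N>0$. There exist $\varepsilon_0,C_*>0$ such that every data set of size $N$ with $E(0)\le\varepsilon_0$ has a global entropy solution with the following properties. As $t\to\infty$, $r\to\infty$, $\Psi$ converges uniformly to a point, $E(t)$ has a limit $E_\infty$, and
\begin{equation}\label{TVdecay}
\tv\{\ln\rho(t)\}+\tv\{\vartheta(t)\}=O(1/t).
\end{equation}
Moreover, one of the following holds.
\begin{enumerate}[(i)]
\item If $K<1/3$ or $E_\infty=0$, the solution isotropizes and converges to a flat Friedmann solution. That is, a $C^1$ reparametrization of $u$ and $v$ gives coordinates $(\eta,x')$ in which $\eta^{-4/(1+3K)}g$ converges uniformly to $c_\infty(-d\eta^2+dx'^2)+g_\infty$, with $c_\infty>0$ and $g_\infty$ a constant metric on $\T^2$.
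\item If $K=1/3$ and $E_\infty>0$, the solution isotropizes, and both $r$ and $e^\Omega$ are $t^{1+o(1)}$.
\item If $K>1/3$ and $E_\infty>0$, the solution does not isotropize:
\[
\mathfrak a\to\frac{2K}{1-K},\qquad \Theta\to\frac1{1-K}\ \text{uniformly},\qquad r\approx t,\qquad e^{\Omega}\approx t^{2K/(1-K)} .
\]
\end{enumerate}
Finally, $E_\infty>0$ whenever $E(0)>C_*|J|^2$.
\end{theorem}

The last condition is open, and it is met arbitrarily close to the Friedmann data. Indeed, keep $f,f_t,\Omega,\rho,\vp$ at their Friedmann values, take $P=\varepsilon\cos2\pi x$ and $P_t=Q=Q_t=0$, and correct $\Omega_t$ by $O(\varepsilon^2)$ to solve \eqref{constr}. Then $J=0<E(0)$. So, for the solutions constructed here, the Friedmann asymptotics attract all small Gowdy-symmetric perturbations exactly when $K\le1/3$. In case (iii) the scale factors grow like the powers $2K/(1+K)$ and $(1-K)/(1+K)$ of proper time.

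The inhomogeneity of the fluid is unrestricted, since $N$ is arbitrary. We do not remove the smallness of $E(0)$, and we do not prove uniqueness of entropy solutions.

The decay \eqref{TVdecay} rests on an idea of Amadori and Christoforou \cite{AC}, introduced for a flocking model. The rarefactions in a front tracking solution are bounded by the decrease of a monotone linear functional over a time window, and this forces the functional to contract from one window to the next. In \cite{AC} the rarefactions leave through a boundary. Here there is no boundary, and they are pushed into shocks by their own spreading, as in the theory of Glimm and Lax \cite{GLax}. Our functional is a variant of that of Nishida \cite{Ni}, in the relativistic setting of Smoller and Temple \cite{ST}.

To use this idea with gravity, we view the fluid as moving without sources on a curved surface, where only curvature can increase the functional. We concentrate the curvature at the vertices of a null grid. This is in the spirit of the locally inertial scheme of \cite{GT}, while the lattice of wave strengths recalls \cite{Da}. The total curvature turns out to be finite, because the entropy inequality forces the area $A$ to grow superlinearly. For the waves we use a corrected energy and conserved charges, as Ringstr\"om does in vacuum \cite{Ri}.

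Section~\ref{S2} defines entropy solutions, and Section~\ref{S3} describes the scheme and the steps of the proof. Section~\ref{S4} treats the linear functional, Section~\ref{S5} the uniform bounds, and Section~\ref{S6} the long-time behavior.

\section{Setting of the problem}\label{S2}

We use the constants
\[
\alpha=\frac{2K}{1-K},\quad \kappa=\frac{1+3K}{1-K},\quad k=\frac{1-K}{1+K},\quad c=\frac{\sqrt K}{1+K},\quad s=\operatorname{artanh}\sqrt K,
\]
and the variables
\[
w=AZ,\qquad \omega=\Omega-\alpha f,\qquad \sigma=\ln w-2\omega=\ln(\pi r^{2+2\alpha}\rho).
\]
Then \eqref{evol} is equivalent to
\begin{equation}\label{geo}
\begin{gathered}
A_{uv}=2(1-K)w,\qquad D_v\Psi_u=-f_v\Psi_u-f_u\Psi_v,\\
\omega_{uv}=\mathcal K:=\kappa Y-(1+3K)Z-\tfrac14\la\Psi_u,\Psi_v\ra .
\end{gathered}
\end{equation}
The $u$-component of the Euler equations reads
\begin{equation}\label{euleru}
(1+K)\partial_v(we^{2\vp})+(1-K)w_u=2w\big((1-K)\Omega_u-2Kf_u\big),
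\end{equation}
and the $v$-component is symmetric. By the choice of $\alpha$, the two become
\begin{equation}\label{fluid}
\partial_v e^{\sigma+2\omega+2\vp}+ke^{2\omega}\partial_ue^\sigma=0,\qquad
\partial_u e^{\sigma+2\omega-2\vp}+ke^{2\omega}\partial_ve^\sigma=0 .
\end{equation}
These are the Euler equations of the two-dimensional metric $e^{2\omega}(-dt^2+dx^2)$, whose curvature is measured by $\mathcal K$. The entropy inequality $\nabla_a(\rho^{1/(1+K)}U^a)\ge0$ becomes
\begin{equation}\label{entropy}
\partial_u e^{\omega+\sigma/(1+K)-\vp}+\partial_v e^{\omega+\sigma/(1+K)+\vp}\ge0 .
\end{equation}

\begin{definition}\label{def}
An \emph{entropy solution} takes the given data at $t=0$ and has the following properties.
\begin{enumerate}[(a)]
\item $\Omega,f,\Psi$ are locally Lipschitz and $f_u,f_v>0$. Their first derivatives, and $\sigma,\vp$, are continuous in $t$ with values in $L^1(\T)$. On bounded time intervals, $\sigma$ and $\vp$ are bounded in $BV(\T)$.
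\item \eqref{geo}, \eqref{fluid} and \eqref{entropy} hold in the sense of distributions.
\item \eqref{constr} holds in the sense of distributions.
\end{enumerate}
\end{definition}

A prime denotes $d/dt$. We set
\begin{gather*}
\tau=\bar f,\qquad \lambda=\bar\Omega+\tfrac12\bar f,\qquad \ell=\tau',\qquad m=\lambda',\qquad M=m+\tfrac\kappa2\ell,\\
\mu_+=\frac{Z\big(1-K+(1+K)e^{2\vp}\big)+\frac14|\Psi_u|^2}{f_u},\qquad
\mu_-=\frac{Z\big(1-K+(1+K)e^{-2\vp}\big)+\frac14|\Psi_v|^2}{f_v}.
\end{gather*}
Note that $\bar\omega=\lambda-\kappa\tau/2$ and $\oint f_u=\oint f_v=\ell/2$.

\begin{proposition}\label{P21}
If (a) and (b) hold on $[0,T]$, then so does (c). Moreover, $J$ is constant and
\begin{gather}
\partial_x\ln f_u=\mu_+-2\Omega_u+f_u-2f_v,\qquad \partial_x\ln f_v=-\mu_-+2\Omega_v-f_v+2f_u,\label{cx}\\
m=\oint\mu_+=\oint\mu_->0,\label{mpos}\\
\begin{gathered}
m'=-2(1+3K)\bar Z-\oint\la\Psi_u,\Psi_v\ra,\qquad \ell'=4(1-K)\bar Z-8\bar Y,\\
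M'=-4\kappa\bar Y-\oint\la\Psi_u,\Psi_v\ra .
\end{gathered}\label{odes}
\end{gather}
\end{proposition}

\begin{proof}
The first constraint says that
\[
\mathcal C=\tfrac12A_{uu}-Af_u^2-\Omega_uA_u+(1+K)we^{2\vp}+\tfrac14A|\Psi_u|^2
\]
vanishes. Since $A_{uu}=2(1-K)w-\partial_xA_u$, this distribution depends continuously on $t$. From \eqref{euleru} and the identity $\partial_v(A|\Psi_u|^2)=-A_u\la\Psi_u,\Psi_v\ra$, we get
\[
\partial_v\mathcal C=-4Kwf_u-A_u\big(Y+f_{uv}+\Omega_{uv}+\tfrac14\la\Psi_u,\Psi_v\ra\big)=-4Kwf_u+2KZA_u=0 .
\]
Hence $\mathcal C=0$, and the second constraint is treated in the same way. Using $\partial_x=\partial_v-\partial_u$ we obtain \eqref{cx}, and integration over $\T$ gives \eqref{mpos}. Integrating \eqref{evol} gives \eqref{odes}. Finally, the equation for $\Psi$ reads
\[
(AP_t)_t-(AP_x)_x=Ae^{2P}(Q_t^2-Q_x^2),\qquad (Ae^{2P}Q_t)_t=(Ae^{2P}Q_x)_x,
\]
so $J$ is constant.
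\end{proof}

Where $\omega$ is constant, \eqref{fluid} is the system of \cite{ST}. Its Riemann invariants and characteristic speeds are $z_i=\vp+(-1)^ic\sigma$ and $\tanh\psi_i$, where $\psi_i=\vp+(-1)^is$ and $i=1,2$. Superscripts $-$ and $+$ denote left and right states, and $[\cdot]$ is right minus left. A discontinuity of speed $\tanh\chi$ is a Lax $i$-shock if it satisfies the jump conditions and $\psi_i^+<\chi<\psi_i^-$.

\begin{lemma}\label{L21}
\begin{enumerate}[(a)]
\item The Lax $i$-shocks with a given left state are given by $[z_i]=-\zeta$ and $[z_{3-i}]=-B(\zeta)$, for $\zeta>0$. The function $B$ is convex, $0\le B(\zeta)\le C\zeta^3$, and $0\le B'\le\frac{1-2c}{1+2c}$.
\item Such a shock satisfies $(-1)^i(\chi-\vp^\pm)\ge\operatorname{artanh}K$ and the inequality \eqref{entropy}.
\item For $j=1,2$, the quantity $e^{\sigma/2}\sinh(\chi-\psi_j)$ has the same modulus on both sides. It changes sign if and only if $j=i$.
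\end{enumerate}
\end{lemma}

\begin{proof}
The jump conditions state that the two quantities $e^\sigma(e^{\pm2(\vp-\chi)}-k)$ are continuous. In terms of $\beta=\tanh(\vp-\chi)$, this means that $\beta^-\beta^+=K$ and that $e^\sigma\beta/(1-\beta^2)$ is continuous. In particular $|\beta^\pm|>K$.

Eliminating $\chi$ gives $|[\vp]|=d(a):=\operatorname{arsinh}(2c\sinh(a/2))$, where $a=|[\sigma]|$. The Lax inequalities give $[\vp]<0$ and $(-1)^i[\sigma]<0$. Thus $B(d+ca)=d-ca$ and $B'=(d'-c)/(d'+c)$. Since $d'$ increases from $c$ to $1/2$ and $d'-c=O(a^2)$, (a) follows.

The $(1+K)$-th power of the entropy flux through the shock is proportional to $|\beta|^K(1-\beta^2)^{(1-K)/2}$. Write $|\beta|=\sqrt K\,y$ ahead of the shock and $|\beta|=\sqrt K/y$ behind it, with $y>1$. The logarithm of the ratio behind/ahead vanishes at $y=1$, and its derivative in $\ln y$ is
\[
K(y^2-1)\Big(\frac1{1-Ky^2}-\frac1{y^2-K}\Big)>0 .
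\]
This proves (b). Since $k\cosh2s=1$, the quantity $e^\sigma\sinh^2(\chi-\psi_j)$ is a linear combination of the two continuous ones. The signs follow from (b) and the Lax inequalities, which proves (c).
\end{proof}

\section{Outline of the proof}\label{S3}

We divide the proof of Theorem~\ref{main} into four steps.

\medskip
$\bullet$ Step 1: Approximate solutions.

Fix a nondecreasing function $\Lambda(t)$, to be chosen in Section~\ref{S5}. Let $1/h$ be a large integer, and put
\[
\delta=h^3,\qquad H(n)=\big(B(n\delta)/\delta-1\big)^+ .
\]
The function $H$ is convex, $H(0)=H(1)=0$, and its slopes are at most $\frac{1-2c}{1+2c}$. The lines $u\in h\Z$ and $v\in h\Z$ divide the cylinder into cells. An approximate solution is defined by the following rules.

\begin{enumerate}
\item \emph{Geometry.} Let $\omega^0$ solve $\omega^0_{uv}=0$ with the data of $\omega$, after adding to $\omega_t$ a constant in $[0,\delta)$ so that $\oint\omega^0_t\in\delta\Z$. Each vertex $o$ with $t_o>0$ carries a weight $\gamma_o$. On the cell with lowest vertex $o$ we set $\omega^\delta=\omega^0(o)+\sum\gamma_{o'}$. The sum runs over the vertices of the universal cover that lie in the closed causal past of $o$ and in $t>0$.

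\item \emph{Weights.} Let $A^\delta,\Psi^\delta$ solve the first two equations of \eqref{geo} with the given data and with $w^\delta=e^{\sigma^\delta+2\omega^\delta}$. They define $\mathcal K^\delta$. Truncate $\mathcal K^\delta$ to $[-\Lambda,\Lambda]$ and integrate it against $du\,dv$ over the part $t>0$ of the cell whose top is $o$. Then $\gamma_o$ is a point of $\frac\delta2\Z$ nearest to the result.

\item \emph{Grid lines.} The functions $\sigma^\delta,\vp^\delta$ are piecewise constant, with jumps on grid lines and on fronts. Across $u=\mathrm{const}$, $\sigma$ and $\vp-\omega$ are continuous. Across $v=\mathrm{const}$, $\sigma$ and $\vp+\omega$ are continuous.

\item \emph{Fronts.} An $i$-front of type $(n,b)\in\Z^2$ has $[z_i]=-n\delta$ and $[z_{3-i}]=-b\delta$. It is either a rarefaction, of type $(-1,0)$, or a shock, with $n\ge1$ and \emph{defect} $\theta=b-H(n)\in(-1,1)$. Its type does not change when it crosses a grid line.

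\item \emph{Speeds.} A front has speed $\tanh\chi$. For a rarefaction, $\chi=\psi_i^+$. For a shock, $\chi$ is that of the Lax shock with the same left state and $\zeta=n\delta$. As is customary, we alter $\chi$ by at most $\delta^2$ so that fronts meet only in pairs and inside cells, and never run into a vertex.

\item \emph{Collisions.} Fronts of different families cross and keep their types. Colliding fronts of one family are replaced by a single front whose type is the sum of the two; type $(0,0)$ is no front. If its defect is at least $1$, it emits a shock $(1,0)$ of the other family and $b$ is lowered by one. As long as its defect is at most $-1$, it emits a rarefaction of the other family and $b$ is raised by one.

\item \emph{Vertices.} Rule (3) produces, just above $o$, the jump $[\sigma]=0$, $[\vp]=2\gamma_o=:j\delta$. It is resolved by $j$ rarefactions of each family if $j>0$, and by one shock $(|j|,0)$ of each family if $j<0$.

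\item \emph{Data.} We approximate the functions $z_i+\int_0^x\omega_t\,dx$ in $L^1_{loc}$ by step functions that increase by $\oint\omega^0_t$ over a period and have variation at most $C(N)$ per period. Their jumps are $\pm\delta$, at distinct points off the grid. Subtracting a primitive of $\partial_t\omega^\delta(0+)$ defines $z_i^\delta$. Each jump is a single front, of type $(\mp1,0)$.
\end{enumerate}

Rule (2) involves only the past of $o$. The derivatives $A^\delta_u,A^\delta_v$ are positive and locally bounded, and
\begin{equation}\label{Lip}
\partial_v|\Psi_u|\le f_u|\Psi_v|,\qquad \partial_u|\Psi_v|\le f_v|\Psi_u| .
\end{equation}
So iteration along characteristics yields a Lipschitz solution $\Psi^\delta$ for as long as $w^\delta$ is bounded. In rule (7), $B(|j|\delta)=O(h^6)\le\delta$ on any bounded time interval once $h$ is small, so $H(|j|)=0$.

For every shock we have $0\le b\le n$ and
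\begin{equation}\label{resid}
|b\delta-B(n\delta)|\le2\min\{\delta,B(n\delta)\}\le C\delta^{2/3}\,n\delta .
\end{equation}
Together with Lemma~\ref{L21}(b), this shows that outgoing $1$-fronts and $2$-fronts separate. Adjacent rarefactions of one family also separate, since their values of $\chi$ differ by $\delta/2+O(\delta^2)$.

We define the \emph{linear functional} and the \emph{rarefaction part} by
\[
L^\delta(t)=\delta\sum_{\rm shocks}\big(n+(1+2c)\theta^+\big),\qquad R^\delta(t)=\delta\cdot\#\{\text{rarefactions}\},
\]
where $\theta^+=\max\{\theta,0\}$.

\medskip
$\bullet$ Step 2: Passage to the limit.

\begin{lemma}\label{L31}
Along a sequence $\delta\to0$, the approximations converge on bounded time intervals to functions satisfying (a) and (b) of Definition~\ref{def}, with $\mathcal K$ truncated to $[-\Lambda,\Lambda]$. Put
\[
L(t)=\limsup L^\delta(t),\qquad \Gamma(t)=\int_0^t\oint|\omega_{uv}| .
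\]
Then $L(0)\le C(N)$, and for $t_1\le t_2$
\begin{gather}
L(t_2)\le L(t_1)+8\big(\Gamma(t_2)-\Gamma(t_1)\big),\label{Lmon}\\
\tv\{\sigma(t)\}+|\vp_x+\omega_t|(\T)+|\bar\sigma'(t)|\le C(K)\big(L(t)+|\bar\omega'(t)|\big).\label{TVL}
\end{gather}
\end{lemma}

$\bullet$ Step 3: The total curvature is finite.

\begin{lemma}\label{L32}
There exist $\Lambda$ and $\varepsilon_0$, depending only on $K$ and $N$, such that the limit is an entropy solution whenever $E(0)\le\varepsilon_0$. Moreover, $\Gamma(\infty)<\infty$ and $E(t)\le CE(0)$.
\end{lemma}

$\bullet$ Step 4: Decay of the functional and identification of the limit.

\begin{lemma}\label{L33}
For the solution of Lemma~\ref{L32}, $L(t)=O(1/t)$.
\end{lemma}

Once the fluid is almost homogeneous, its mean values obey perturbed ordinary differential equations. We analyze them in Subsection~\ref{S63}.

\section{The linear functional}\label{S4}

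\subsection{Local decay}
Call a collision of a rarefaction and a shock of the same family a \emph{cancellation}.

\begin{proposition}\label{P41}
The functional $L^\delta$ increases only at vertices, and there by at most $4|\gamma_o|$. Each cancellation, and each emission of a shock, lowers it by at least $2c\delta$. There are finitely many fronts and collisions in any bounded time interval.
\end{proposition}

\begin{proof}
In a cancellation, $n$ drops by one and $\theta$ grows by at most $\frac{1-2c}{1+2c}$. So $L^\delta/\delta$ changes by at most $-1+(1-2c)=-2c$. When two shocks merge, $n$ is additive. The new defect is at most the sum of the old ones, because $H$ is superadditive. In both cases the new defect is less than $2$.

Emitting a shock adds $1$ to $\sum n$ and removes $1$ from $\sum\theta^+$, which is again a change of $-2c$. Emitting rarefactions leaves $\theta^+=0$. A vertex adds at most $2|j|\delta=4|\gamma_o|$.

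Hence cancellations and emitted shocks are finite in number. Every other merger lowers the number of shocks, so finitely many fronts are created. On the universal cover, two fronts of different families cross at most once.
\end{proof}

By rule (3), the measure $\partial_x\vp^\delta+\partial_t\omega^\delta$ on a time slice is carried by the fronts. Its total mass is $\mathcal H^\delta=\oint\partial_t\omega^\delta$. Therefore $R^\delta-\delta\sum_{\rm shocks}(n+b)=2\mathcal H^\delta$. Since $0\le b\le n$ and $\theta^+<1$, we obtain
\begin{equation}\label{LR}
L^\delta\le3R^\delta+6|\mathcal H^\delta|,\qquad V^\delta:=\delta\sum_{\rm fronts}|n|\le3L^\delta+2|\mathcal H^\delta| .
\end{equation}
The jump of $\omega^\delta$ across a grid line changes by $\gamma_o$ at each vertex $o$ on that line. Thus
\begin{equation}\label{omt}
|\partial_t\omega^\delta(t)|(\T)\le C(N)+2\sum_{t_o\le t}|\gamma_o| .
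\end{equation}

\subsection{Proof of Lemma~\ref{L31}}
Fix a bounded time interval. It contains $O(h^{-2})$ vertices, and $\gamma_o=O(h^2)$. Hence $L^\delta$ and $V^\delta$ are bounded, and the jumps of $\omega^\delta$ are $O(h)$. The $x$-variations of $\sigma^\delta$ and $\vp^\delta$ are bounded by $V^\delta/c$ and $V^\delta+|\partial_t\omega^\delta|(\T)$. No discontinuity is faster than light, so the same quantities bound the Lipschitz constants in time with values in $L^1$. In particular $\sigma^\delta$ and $\vp^\delta$ are bounded.

Along a diagonal sequence, $\sigma^\delta$ and $\vp^\delta$ converge in $C_tL^1_x$, and $\omega^\delta$ converges uniformly to a Lipschitz function. Then $A^\delta_u$ and $A^\delta_v$ converge boundedly in $C_tL^1_x$. By \eqref{Lip} and Gronwall's inequality in $L^1$, so do $\Psi^\delta$ and its first derivatives. Therefore $\mathcal K^\delta\to\mathcal K$ in $L^1$.

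The rounding errors in rule (2) add up to $O(\delta h^{-2})=O(h)$. So $\omega$ solves the truncated wave equation, $\partial_t\omega^\delta(t)\rightharpoonup\omega_t(t)$ for each $t$, and $\mathcal H^\delta\to\bar\omega'$ uniformly. Since $du\,dv=2\,dx\,dt$,
\begin{equation}\label{gam}
\limsup\sum_{t_1<t_o\le t_2}|\gamma_o|\le2\big(\Gamma(t_2)-\Gamma(t_1)\big).
\end{equation}
Now \eqref{Lmon} and \eqref{TVL} follow from Proposition~\ref{P41}, \eqref{LR} and lower semicontinuity.

By rule (3), the left sides of \eqref{fluid} and \eqref{entropy} put no mass on the grid lines. On a shock front the jump relations fail by $O(\delta^{2/3}n\delta)$, by \eqref{resid} and Lemma~\ref{L21}. On a rarefaction front they fail by $O(\delta^2)$. The total error is $O(\delta^{2/3}V^\delta)$, which tends to zero. The products $e^{2\omega^\delta}\partial_ue^{\sigma^\delta}$ and $e^{2\omega^\delta}\partial_ve^{\sigma^\delta}$ pass to the limit, because the measures are bounded and $\omega^\delta$ converges uniformly to a continuous function. \qed

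\subsection{Control of the rarefaction part}
The next lemma is our counterpart of the main estimate of \cite{AC}.

\begin{lemma}\label{L41}
Let $T=t_2-t_1>0$. Suppose that on $[t_1,t_2]$, for all small $\delta$, we have $|\vp^\delta|\le C_1$ and $C_1^{-1}\le w^\delta/w_0\le C_1$, for some number $w_0>0$. Then, as $\delta\to0$,
\begin{equation}\label{key}
\frac1T\int_{t_1}^{t_2}R^\delta\,dt\le C\Big(\frac1T+\sum_{\rm collisions}|\Delta L^\delta|\Big)+o(1).
\end{equation}
The sum runs over the collisions in $(t_1,t_2]$, and $C$ depends only on $K$ and $C_1$.
\end{lemma}

\begin{proof}
Fix a family $i$. We measure the length of intervals in a time slice by the form
\[
\sqrt{w/w_0}\,(\cosh\psi_i\,dx-\sinh\psi_i\,dt)=\tfrac12\sqrt{w/w_0}\,(e^{-\psi_i}dv-e^{\psi_i}du).
\]
By rule (3), its restriction to a grid line is the same from both sides. Its restrictions to a front are $j^\pm dt$, where
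\[
j^\pm=\sqrt{w^\pm/w_0}\;\frac{\sinh(\chi-\psi_i^\pm)}{\cosh\chi}.
\]
The length of the interval between two fronts changes at the rate
\[
j^-(\text{right end})-j^+(\text{left end})+\sum_{\text{fronts inside}}(j^--j^+).
\]
Up to errors $O(\delta^{2/3}|n|\delta)$, whose sum over all fronts is $o(1)$, we have:
\begin{itemize}
\item $j^-=j^+$ on a front of the other family;
\item $j^+=-j^-=:a_S\ge0$ on an $i$-shock $S$;
\item $j^+=0$ and $j^-=:e_F\approx\delta$ on an $i$-rarefaction $F$.
\end{itemize}
For shocks this is Lemma~\ref{L21}(c) with \eqref{resid}. For rarefactions it follows from rule (5), by expanding to first order in $\delta$ and using $\coth2s=1/(2c)$. In particular, the length $G\le C$ of the whole circle satisfies
\[
G'=\sum_Fe_F-2\sum_Sa_S+o(1).
\]

For each $i$-rarefaction $F$, let $l_F$ be the length of the gap between $F$ and the nearest $i$-front on its left. These gaps are disjoint. Up to the same errors, $l_F'=e_F$ if that neighbor is a rarefaction, and $l_F'=e_F-a_S$ if it is a shock $S$. Define
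\[
\Pi=\sum_F\min\{l_F,T\delta\}-\tfrac12G,\qquad\text{so that}\quad |\Pi|\le C .
\]
Each shock is the left neighbor of at most one rarefaction, so the terms $a_S$ are compensated by $-G'/2$. At most $G/(T\delta)$ gaps have length $T\delta$ or more. Hence, between collisions and vertices,
\begin{equation}\label{Pi}
\Pi'\ge\tfrac12\sum_Fe_F-\sum_{l_F\ge T\delta}e_F-o(1)\ge\tfrac12\sum_Fe_F-\frac CT-o(1).
\end{equation}

It remains to bound the downward jumps of $\Pi$. Crossings and mergers do not affect the gaps of the family concerned. Inserting $i$-rarefactions divides a gap, and this does not lower $\Pi$ because $\min\{\cdot,T\delta\}$ is subadditive. Removing an $i$-rarefaction, or inserting an $i$-shock, lowers $\Pi$ by at most $T\delta$. These events occur only at cancellations, emissions of shocks, and vertices. By Proposition~\ref{P41}, the total loss is at most
\[
\frac T{2c}\sum_{\rm collisions}|\Delta L^\delta|+O(\delta h^{-2}).
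\]
We integrate \eqref{Pi}, use $e_F\approx\delta$, and add the two families to obtain \eqref{key}.
\end{proof}

\section{Uniform bounds}\label{S5}

In this section we prove Lemma~\ref{L32}. All constants, including those implicit in $\lesssim$ and $\approx$, depend only on $K$ and $N$.

\subsection{Removing the truncation}
Put $\Gamma_*=M(0)+2$, and suppose that $\Gamma(T)\le\Gamma_*$. Transport along characteristics gives
\[
\|\omega_u(t)\|_{L^1}+\|\om\omega_v(t)\|_{L^1}\lesssim1\qquad\text{on }[0,T].
\]
By Lemma~\ref{L31}, the variations of $\sigma,\vp,\omega$ and the derivatives $\bar\sigma',\bar\omega'$ are then bounded. Hence $w\le e^{C(1+t)}$. This bounds $A_u$ and $A_v$, and then $|\Psi_u|$ and $|\Psi_v|$ by \eqref{Lip}. Since $A$ is increasing in time, we find $|\mathcal K|\le\Lambda(t)$ on $[0,T]$, with a function $\Lambda$ that depends only on $K$ and $N$. We use this $\Lambda$ in the scheme. The truncation is then inactive on $[0,T]$, and Proposition~\ref{P21} applies there.

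Let $[0,T)$ be the maximal interval on which
\begin{equation}\label{boot}
\Gamma\le\Gamma_*,\qquad \int_0^t\oint|\Psi_u||\Psi_v|\le1,\qquad E\le1,\qquad |P|+|Q|\le N+1 .
\end{equation}
All four quantities are continuous in $t$. We shall improve each bound, which gives $T=\infty$.

Since $m$ and $\ell$ are positive, \eqref{odes} yields
\begin{equation}\label{YZ}
M+4\kappa\int_0^t\bar Y\le M(0)+1,\qquad 2(1+3K)\int_0^t\bar Z\le M(0)+1 .
\end{equation}
Therefore $\Gamma\le M(0)+1$, which improves the first bound. By \eqref{cx} and \eqref{mpos}, $\ln f_u$ and $\ln f_v$ have bounded variation, and $\tv\{f\}\le\ell$. Thus, pointwise,
\begin{equation}\label{comp}
f_u\approx f_v\approx\ell,\quad A\approx\bar A\approx e^{2\tau},\quad w\approx\bar w,\quad |\vp-\bar\vp|+|\omega-\bar\omega|\lesssim1 .
\end{equation}

Adding the two expressions for $m$ in \eqref{mpos} gives $m\ell\bar A\approx\bar we^{2|\bar\vp|}+E$. The one in which $\bar\vp$ has the favorable sign gives $m\ell\bar A\lesssim\bar w+E$. Hence
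\begin{equation}\label{en}
m\ell\bar A\approx\bar we^{2|\bar\vp|}+E\approx\bar w+E .
\end{equation}

\subsection{Growth of the area}
By \eqref{entropy}, the integral $\oint w^{1/(1+K)}e^{-k\omega}\cosh\vp$ is nondecreasing. Therefore
\begin{equation}\label{ent}
\bar w\,e^{(1+K)|\bar\vp|}\gtrsim e^{(1-K)\bar\omega}\approx e^{(1-K)\lambda}\bar A^{-(1+3K)/4}.
\end{equation}
Let $X=\bar A'\approx\ell\bar A$. It is increasing, because $X'=8(1-K)\bar w$. Since $\lambda'=m$, estimates \eqref{en} and \eqref{ent} give
\[
-\big(e^{-(1-K)\lambda}\big)'\gtrsim\frac{\bar A^{-(1+3K)/4}}{X}.
\]
Integrating, and using the monotonicity of $X$, we find
\[
1\gtrsim\int_0^t\frac{\bar A^{-(1+3K)/4}}{X^2}\,d\bar A\ge\frac{\bar A(t)^{3(1-K)/4}-\bar A(0)^{3(1-K)/4}}{X(t)^2}.
\]
Together with $X\ge X(0)$, this proves
\begin{equation}\label{growth}
X\gtrsim\bar A^{3(1-K)/8},\qquad\text{and hence}\qquad\int_0^T\frac{dt}{\bar A}=\int\frac{d\bar A}{\bar AX}\lesssim1 .
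\end{equation}

\subsection{The energy of the waves}
By \eqref{boot}, the hyperbolic and coordinate norms are comparable. In the coordinates $(P,Q)$ let
\[
\Psi_*(t)=\frac{\oint r\Psi}{\oint r},\qquad W=\Psi-\Psi_* ,
\]
and regard $W$ as a tangent vector at $\Psi$. Define
\[
a_+=r(\Psi_u+f_uW),\qquad a_-=r(\Psi_v+f_vW),\qquad \mathcal N^2=\oint|a_+|^2+|a_-|^2 .
\]
We have $(rW)_x=a_--a_+$ and $\oint rW=0$, so $\|rW\|_\infty\lesssim\mathcal N$. Also $\|W\|_\infty\lesssim\|\Psi_x\|_{L^1}$. Since $\ell\lesssim1$, it follows that
\begin{equation}\label{NE}
\mathcal N\approx\sqrt E,\qquad |\mathcal N-\sqrt E|\lesssim\ell\sqrt E,\qquad \|W\|_\infty\lesssim e^{-\tau}\mathcal N .
\end{equation}

Replacing $P,Q$ by the components of $\Psi_*$ in the coefficients of $J$ changes $J$ by $O(\mathcal N^2)$. Hence $|\oint A\Psi_t|\lesssim|J|+\mathcal N^2$. Moreover, $r=e^\tau(1+O(\ell))$ and $\Psi_*'\oint r=\oint r\Psi_t+\oint r_tW$. Therefore
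\begin{equation}\label{drift}
|\Psi_*'|\lesssim e^{-2\tau}\big(|J|+\mathcal N^2\big)+\ell e^{-\tau}\mathcal N .
\end{equation}

The equation for $\Psi$ gives
\begin{gather}
D_va_+=r\big(((1-K)Z-Y)W+f_u(D_vW-\Psi_v)\big),\notag\\
D_vW-\Psi_v=-\tfrac12\Psi_*'+O(|\Psi_v||W|),\label{DW}
\end{gather}
and symmetric formulas for $D_ua_-$. Using $\ell^2\approx\bar Y$ and $\mathcal N\lesssim1$, we deduce
\begin{equation}\label{Node}
|\mathcal N'|\lesssim\big(\bar Y+\bar Z+\ell e^{-\tau}\big)\mathcal N+\ell e^{-\tau}|J| .
\end{equation}
The coefficients have bounded integrals, by \eqref{YZ} and $\tau'=\ell$. Since $|J|\lesssim\sqrt{E(0)}$, Gronwall's inequality gives $E\lesssim E(0)$. Then \eqref{growth} and \eqref{drift} give
\[
\int_0^T\oint|\Psi_u||\Psi_v|\lesssim E(0),\qquad \|W\|_\infty+\int_0^T|\Psi_*'|\lesssim\sqrt{E(0)} .
\]
For small $\varepsilon_0$ these estimates improve the remaining bounds in \eqref{boot}. Hence $T=\infty$, and Lemma~\ref{L32} is proved. \qed

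\medskip
We record some consequences. Since $X\ge X(0)$, we have $\tau\to\infty$. By \eqref{NE} and \eqref{drift}, $\Psi$ converges uniformly to a point. By \eqref{odes}, $m$ and $\ell$ have limits. By \eqref{YZ}, \eqref{en} and \eqref{growth}, $\int M\,d\tau=\int M\ell\,dt$ is finite, so these limits vanish. Thus
\begin{equation}\label{eps1}
\epsilon_1:=M+\frac1X\to0,\qquad\int^\infty\epsilon_1\,d\tau<\infty .
\end{equation}
By \eqref{NE} and \eqref{Node}, $E$ has a limit $E_\infty$. Integrating \eqref{Node} backwards from infinity gives
\begin{equation}\label{back}
E(t)\le C_*'\big(E_\infty+|J|^2e^{-2\tau}\big).
\end{equation}
At $t=0$, this proves the last assertion of Theorem~\ref{main}.

\section{Long-time behavior}\label{S6}

From now on $t$ is large, and constants may depend on the solution. We put $q=m/\ell$, so that $\mathfrak a=q-\frac12$.

\subsection{An almost monotone quantity}
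We first remove the oscillating terms from \eqref{odes}. Write
\[
\la\Psi_u,\Psi_v\ra=\partial_v\la\Psi_u,W\ra-\la D_v\Psi_u,W\ra-\la\Psi_u,D_vW-\Psi_v\ra .
\]
By \eqref{en} we have $E/\bar A\lesssim m\ell$, and by \eqref{drift} we have $|\Psi_*'|\lesssim\ell/X+\ell M$. With \eqref{NE} and \eqref{DW}, this gives
\[
\oint\la\Psi_u,\Psi_v\ra=\xi_1'+O(\epsilon_1\ell M),\qquad \xi_1=\tfrac12\oint\la\Psi_u,W\ra=O(\ell M).
\]
Next let $\xi_2=\oint(f-\tau)f_t=O(\ell^2)$. Since $4Y=f_t^2-f_x^2$,
\begin{equation}\label{Yav}
4\bar Y=\ell^2+\xi_2'-4\oint(f-\tau)f_{uv}=\ell^2+\xi_2'+O(\ell^2M).
\end{equation}
Hence $\widetilde M=M+\xi_1+\kappa\xi_2=M(1+O(\ell))$ satisfies
\begin{equation}\label{Mt}
\widetilde M'=-\kappa\ell^2+O(\epsilon_1\ell M).
\end{equation}

Define $\mathcal F=2\ln\widetilde M+2\tau-2\bar\omega/\kappa$. Since $\bar\omega'=M-\kappa\ell$, we obtain
\begin{equation}\label{F}
\frac{d\mathcal F}{d\tau}=-\frac2\kappa\,\frac{(q-\kappa/2)^2}{q+\kappa/2}+O(\epsilon_1),\qquad
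e^{\mathcal F}\approx M^2\bar Ae^{-2\bar\omega/\kappa}\gtrsim m\ell\bar Ae^{-2\bar\omega/\kappa}.
\end{equation}
By \eqref{eps1}, $\mathcal F$ is bounded above. It either converges or tends to $-\infty$.

\begin{lemma}\label{L61}
We have $|\vp|\lesssim1$, $\bar w\approx m\ell\bar A$, and $\ell\approx M\approx1/t$. The ratio $q$ is bounded and Lipschitz in $\tau$. Moreover,
\begin{equation}\label{eps2}
\epsilon_2:=E/\bar w\lesssim Ee^{-(1-K)\bar\omega}\lesssim
\begin{cases}e^{-(1-K)\bar\omega}\lesssim1&\text{if }E_\infty>0,\\ \bar A^{-3(1-K)/4}&\text{if }E_\infty=0 .\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
If $E_\infty>0$, then $m\ell\bar A\gtrsim1$ by \eqref{en}, and \eqref{F} bounds $\bar\omega$ from below. If $E_\infty=0$, then $E\lesssim1/\bar A$ by \eqref{back}. In this case $e^{(1-K)\bar\omega}\gtrsim\bar A^{-(1+3K)/4}$, because $\lambda$ is increasing. This proves the stated bounds on $Ee^{-(1-K)\bar\omega}$.

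Dividing \eqref{en} by \eqref{ent} gives
\[
e^{(1-K)|\bar\vp|}\lesssim1+Ee^{-(1-K)\bar\omega}\lesssim1 .
\]
So $\vp$ is bounded and $\bar w\gtrsim e^{(1-K)\bar\omega}\gtrsim E$. This yields \eqref{eps2} and $\bar w\approx m\ell\bar A$, that is, $\bar Z\approx m\ell$.

Now \eqref{odes} gives $|m'|\lesssim m\ell$ and
\[
-C(1+q)\le\frac{d\ln q}{d\tau}\le C-\frac qC .
\]
Hence $q$ is bounded and Lipschitz, and $M\approx\ell$. Finally, \eqref{Mt} gives $(1/\widetilde M)'\approx1$.
\end{proof}

\subsection{Proof of Lemma~\ref{L33}}
By Lemma~\ref{L61},
\[
\oint|\mathcal K|\lesssim t^{-2},\qquad|\bar\omega'|\lesssim1/t ,
\]
and the logarithmic derivatives of $m$, $\ell$ and $\bar A$ are $O(1/t)$. So $w\approx\bar w(t_1)$ on $[t_1,2t_1]$.

Since $\Gamma(\infty)<\infty$, estimates \eqref{LR}--\eqref{gam} bound the $x$-variations of $\sigma^\delta$ and $\vp^\delta$ on this interval, for small $\delta$, independently of $t_1$. Their mean values and $\omega^\delta$ converge uniformly. Hence Lemma~\ref{L41} applies on subintervals of $[t_1,2t_1]$, with $C_1$ independent of $t_1$.

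Let $t_2=(1+a)t_1$ with $0<a\le1$. By Proposition~\ref{P41}, \eqref{LR} and \eqref{gam},
\begin{gather*}
L^\delta(t_2)\le\frac3{at_1}\int_{t_1}^{t_2}R^\delta\,dt+\frac C{t_1}+o(1),\\
\sum_{\rm collisions}|\Delta L^\delta|\le L^\delta(t_1)-L^\delta(t_2)+\frac C{t_1}+o(1).
\end{gather*}
Inserting \eqref{key} and letting $\delta\to0$, we find
\[
L(t_2)\le\frac{C_2}{1+C_2}L(t_1)+\frac C{at_1},
\]
with $C_2$ independent of $a$ and $t_1$. Choose $a$ so that $(1+a)C_2<1+C_2$. Then $tL(t)$ is bounded along a geometric sequence of times, and \eqref{Lmon} covers the times in between. \qed

\subsection{Proof of Theorem~\ref{main}}\label{S63}
From \eqref{cx} we obtain
\begin{gather*}
\partial_x\ln\Theta=\sigma_x+(1-2\alpha)f_x-\mu_++\mu_-,\\
\partial_x\vartheta=(\vp_x+\omega_t)+\tfrac\kappa2f_t-\tfrac12(\mu_++\mu_-).
\end{gather*}
By Lemma~\ref{L33} and \eqref{TVL}, the variations of $\ln\rho$, $\ln\Theta$ and $\vartheta$ are $O(1/t)$. This proves \eqref{TVdecay}.

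Let $\Theta_*=\exp\oint\ln\Theta$. Then $\Theta=\Theta_*(1+O(\ell))$ and $\Theta_*\approx q$. We have
\[
\ln\Theta=\sigma+2\omega-2f-\ln f_u-\ln f_v,\qquad \Big(\oint\ln f_u\Big)'=2\oint\frac{f_{uv}}{f_u}=O(\ell),
\]
and the same bound holds for $f_v$. By \eqref{TVL}, $\Theta_*$ is therefore Lipschitz in $\tau$.

The fluid part of $\mu_+$ equals $\Theta\big((1-K)f_v+(1+K)f_ue^{2\vartheta}\big)$, and that of $\mu_-$ is symmetric. So \eqref{mpos} becomes
\begin{equation}\label{qq}
q=\tfrac12\Theta_*\big(1-K+(1+K)e^{\pm2\bar\vartheta}\big)(1+O(\ell))+q_\pm,\qquad 0\le q_\pm\lesssim q\epsilon_2 .
\end{equation}
Averaging the two identities gives
\begin{equation}\label{qge}
q\ge\Theta_*\big(1+(1+K)\sinh^2\bar\vartheta\big)-O(\ell).
\end{equation}

Put $\tilde\ell=\ell-((1-K)\Theta_*-2)\xi_2$ and $\tilde q=\widetilde M/\tilde\ell-\kappa/2=q+O(\ell)$. By \eqref{odes}, \eqref{Yav} and \eqref{Mt},
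\begin{equation}\label{avg}
\begin{gathered}
\frac{d\ln\tilde\ell}{d\tau}=(1-K)\Theta_*-2+O(\epsilon_1),\\
\frac{d\tilde q}{d\tau}=2\tilde q-(1-K)\Theta_*\Big(\tilde q+\frac\kappa2\Big)+O(\epsilon_1).
\end{gathered}
\end{equation}

We claim that
\begin{equation}\label{claim}
\text{if $\mathcal F$ is bounded below, then}\quad q\to\frac\kappa2,\quad\Theta_*\to\frac1{1-K}.
\end{equation}
Indeed, \eqref{F} then gives $\int(q-\kappa/2)^2d\tau<\infty$, and $q$ is Lipschitz, so $q\to\kappa/2$. By the second equation in \eqref{avg}, the mean of $(1-K)\Theta_*$ over $\tau$-intervals of any fixed length tends to $1$. Since $\Theta_*$ is Lipschitz, the claim follows.

\medskip
\emph{Cases (ii) and (iii).} Here $E_\infty>0$ and $1-K\ge2/\kappa$. By \eqref{en}, \eqref{ent} and \eqref{F},
\[
e^{\mathcal F}\gtrsim\big(1+e^{(1-K)\bar\omega}\big)e^{-2\bar\omega/\kappa}\ge1 .
\]
So \eqref{claim} applies, and $\mathfrak a\to(\kappa-1)/2=2K/(1-K)$.

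If $K=1/3$, then $q$ and $\Theta_*$ both tend to $3/2$, and \eqref{qge} forces $\bar\vartheta\to0$. By \eqref{avg}, $\ln\ell=-(1+o(1))\tau$. Since $\ell\approx1/t$ and $\mathfrak a\to1$, both $\tau$ and $\bar\Omega$ are $(1+o(1))\ln t$. This proves (ii).

If $K>1/3$, then $1-K>2/\kappa$, and the upper bound on $\mathcal F$ shows that $\bar\omega$ is bounded. By \eqref{en} and \eqref{F}, $m\ell\bar A\approx1$. Since $m\approx\ell\approx1/t$, we get $r\approx t$ and $e^\Omega=e^\omega r^\alpha\approx t^\alpha$. This proves (iii).

\medskip
\emph{Case (i).} We first show that $\epsilon_2\to0$. For $E_\infty=0$ this is \eqref{eps2}. Let $E_\infty>0$ and $K<1/3$, so that $\kappa/2<1/(1-K)$. Then \eqref{claim} and \eqref{qge} exclude a lower bound on $\mathcal F$, so $\mathcal F\to-\infty$. Since $m\ell\bar A\gtrsim1$, \eqref{F} gives $\bar\omega\to\infty$, and \eqref{eps2} gives $\epsilon_2\to0$.

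By \eqref{qq}, both $\bar\vartheta$ and $\Theta_*-q$ are $O(\epsilon_1+\epsilon_2)$. Hence \eqref{avg} becomes
\[
\frac{d\tilde q}{d\tau}=(1-K)\,\tilde q\,\Big(\frac32-\tilde q\Big)+O(\epsilon_1+\epsilon_2).
\]
As $q$ is positive and bounded, it tends to $0$ or to $3/2$. In the first case \eqref{avg} would give $X\approx\ell\bar A=e^{o(\tau)}$, contrary to \eqref{growth}. Hence $q\to3/2$, and the solution isotropizes.

If $K<1/3$, then $d\bar\omega/d\tau\to(3-\kappa)/2>0$. So in all of case (i), $\epsilon_2$ decays exponentially in $\tau$, by \eqref{eps2}. The equilibrium $3/2$ is linearly stable, and therefore
\begin{equation}\label{int}
\int^\infty\big(\|\Theta-\tfrac32\|_\infty+\|\vartheta\|_\infty+\epsilon_2\big)\,\ell\,dt<\infty .
\end{equation}

It remains to prove the convergence of the metric. Let $\nu=(1+3K)/2$. By \eqref{evol},
\[
\partial_v\ln(r^\nu)_u=(1-K)f_v\big(\Theta-\tfrac32\big),
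\]
and symmetrically for $(r^\nu)_v$. By \eqref{int},
\[
(r^\nu)_u=a_1(u)(1+o(1)),\qquad(r^\nu)_v=a_2(v)(1+o(1)),
\]
uniformly, where $a_1,a_2$ are positive, continuous and periodic. They have the same mean, because $\oint(r^\nu)_x=0$. Put
\[
\eta=\int_0^ua_1+\int_0^va_2,\qquad x'=\int_0^va_2-\int_0^ua_1 .
\]
Then $\eta$ is well defined on the cylinder, $x'$ is a periodic coordinate, and $r^\nu=\eta(1+o(1))$.

Finally, let $\Xi=2\Omega-\ln Y-3(1+K)f$. By \eqref{evol} and \eqref{constr},
\[
\Xi_u=f_u\Big(\Theta\big((1+K)e^{2\vartheta}-(1-K)\big)-3K\Big)+\frac{|\Psi_u|^2}{4f_u},
\]
and symmetrically for $\Xi_v$. The $L^1(\T)$ norms of $\Xi_u$ and $\Xi_v$ tend to zero, and they are integrable in time by \eqref{int}. So $\Xi$ converges uniformly to a constant. Since $Y=(r^\nu)_u(r^\nu)_v/(\nu^2r^{1+3K})$, it follows that
\[
e^{2\Omega}=4c_\infty r^2a_1a_2(1+o(1))
\]
for some $c_\infty>0$. Moreover, $4a_1a_2(-dt^2+dx^2)=-d\eta^2+dx'^2$, and $\Psi$ converges to a point. Substituting in \eqref{metric} gives (i) and completes the proof. \qed

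\end{document}
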